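\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\tdim}{tdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
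\DeclareMathOperator{\SU}{SU}

\title[Codimension and foliation factors]{Codimension of foliations and von Neumann algebras of homogeneous actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the von Neumann algebra of a foliation can detect its codimension. For every $q\ge1$ we exhibit a real-analytic foliation of codimension $q$ on a closed manifold whose von Neumann algebra arises from no $C^1$ foliation of smaller codimension. We first show that a homogeneous space $G/K$ of a locally compact group is a manifold, of dimension at most $d$, as soon as $G$ carries a suitable almost additive function with values in $\R^d$. We then construct such a function from any countable-to-one Borel map that sends the orbits of a strongly ergodic subgroup of $G$ into the orbits of a $C^1$ pseudogroup on a $d$-manifold. For strongly ergodic free subgroups $\Gamma$ of compact groups acting essentially freely on $G/K$, this determines the least codimension in which the factor $L^\infty(G/K)\rtimes\Gamma$ is realised: it is $\dim G/K$ if $G$ acts through a Lie group, and otherwise there is no realisation at all.
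\end{abstract}

\maketitle

\section{Introduction}

A foliation determines a measured equivalence relation, and a measured equivalence relation determines a von Neumann algebra. The first passage discards the transverse topology, and the second discards the points. This paper concerns how much of the transverse differentiable structure survives both.

The von Neumann algebra of a foliation was introduced by Connes \cite{Connes:foliation,Connes:book}. In the amenable case it retains very little. By \cite{CFW}, all amenable ergodic foliations of type~II give the same equivalence relation up to stable isomorphism, and hence the same factor. A linear flow with dense orbits on a torus of any dimension cannot be told apart from the Kronecker flow on the $2$-torus. Beyond the amenable case, much is known about the geometry \emph{along} the leaves. Zimmer \cite{Zimmer:foliations} recovered the local geometry of higher-rank locally symmetric leaves from the equivalence relation, and Gaboriau's $\ell^2$-Betti numbers \cite{Gaboriau} bound the dimension of contractible leaves from below.

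Less is known \emph{across} the leaves. Non-vanishing of certain secondary classes has consequences for type and amenability \cite{Connes:book,HK}. Zimmer's cocycle superrigidity theorem \cite{Zimmer:book} constrains the derivative when the dynamics come from a higher-rank lattice, but says nothing about free groups. The results closest to ours are those of Ioana \cite{Ioana:JEMS,Ioana:Crelle}. He considers two countable dense subgroups acting by translation on their ambient groups, one of them with spectral gap or strongly ergodically. Under suitable hypotheses, he shows that a stable orbit equivalence forces the ambient groups to be locally isomorphic. Both actions in these theorems are translation actions, and the proofs use the group structure on both sides.

This leaves a basic question. Can a foliation factor require a large codimension, and if so, which codimensions occur? The competing foliation is now arbitrary. It need not be homogeneous or Riemannian, its leaves may have any dimension, and the isomorphism is only one of von Neumann algebras. We have not found this question answered, or posed in exactly this form, in the literature. Our answer is that every codimension occurs. For $q\ge2$, the examples are suspensions of free groups of isometries of the sphere $S^q$.

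The proof has a geometric half and a measure-theoretic half. The geometric half, in Section~\ref{sec:coordinates}, makes no mention of dynamics. Let $K$ be a closed subgroup of a locally compact group $G$. Suppose that $\varphi\colon G/K\to\R^w$ vanishes only at the base point, in a locally uniform sense, and that near the identity it is additive up to an error of smaller order. We prove that $G/K$ is then a manifold of dimension at most $w$. No continuity of $\varphi$ is assumed away from the base point, and the argument is a volume count.

The measure-theoretic half, in Section~\ref{sec:increments}, produces $\varphi$. Let $\Gamma\le G$ be strongly ergodic, and let $\pi\colon G/K\to\R^d$ be a measurable injection in whose coordinates $\Gamma$ acts piecewise differentiably. The increments $g\mapsto\pi(ghK)-\pi(gK)$, for $h$ close to the identity, are almost equivariant for the derivatives of this action. Strong ergodicity forces them, once normalised, to approach a fixed vector space of dimension at most $d$. So although $\pi$ is only measurable, its increment in the direction $h$ is described to first order by a single vector $\varphi(h)$. The idea of comparing a map with its right translates by small elements comes from \cite{Ioana:JEMS,Ioana:Crelle}, and goes back to the work of Popa and Furman on cocycle superrigidity (see \cite{Furman}). Here the derivative of the target takes the place of its group structure. The way that we exclude small subgroups is modelled on Gleason's estimates for Hilbert's fifth problem (see \cite{Tao}).

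In Section~\ref{sec:factors} we combine the two halves with Popa and Vaes' theorem on uniqueness of Cartan subalgebras \cite{PV}. Our main theorem, Theorem~\ref{thm:main}, computes the least codimension of $L^\infty(G/K)\rtimes\Gamma$ for $G$ compact and $\Gamma$ free and strongly ergodic. It allows the competing foliation any quasi-invariant transverse measure and any twist. We end with remarks on the hypotheses and on what we do not prove. An appendix contains the facts that we use about convergence in measure and about ultrapowers.

\section{Preliminaries: differentiable models}\label{sec:prelims}

We begin by fixing the class of equivalence relations that we compare against, and reducing them to a normal form in Euclidean space. Manifolds and locally compact groups are always Hausdorff and second countable.

\begin{defn}\label{dfn:relation}
A \emph{$C^1$ relation of dimension $d$} is an equivalence relation $R$ on a $d$-manifold $T$ that is the union of the graphs of countably many $C^1$ diffeomorphisms between open subsets of $T$.
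\end{defn}

\begin{example}\label{ex:foliation}
The orbit relation of a countable group of $C^1$ diffeomorphisms is a $C^1$ relation. So is the orbit relation of an \'etale Lie groupoid. If $(V,\cF)$ is a $C^1$ foliation of codimension $d$ and $T$ is a complete transversal, then the relation $R_\cF$ on $T$ of lying in the same leaf is a $C^1$ relation of dimension $d$. It is exhausted by the graphs of countably many holonomy maps.
\end{example}

Given a locally compact group $G$, we fix a probability measure $\nu$ on $G$ equivalent to Haar measure. For a closed subgroup $K$, we give $G/K$ the image of $\nu$.

\begin{defn}
A countable subgroup $\Gamma\le G$ is \emph{strongly ergodic} if $\nu(B_n)(1-\nu(B_n))\to0$ for every sequence of Borel sets $B_n\subseteq G$ such that $\nu(\gamma B_n\mathbin{\triangle}B_n)\to0$ for all $\gamma\in\Gamma$.
\end{defn}

A strongly ergodic subgroup acts ergodically on $G$, and so is dense. If $G$ is compact and $\Gamma$ has spectral gap on $L^2(G)$, then $\Gamma$ is strongly ergodic.

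\begin{example}\label{ex:gap}
We will use two sources of spectral gap.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{item:gap Lie} Let $G$ be a connected compact simple Lie group. Every finitely generated dense subgroup whose adjoint matrices, in some basis of the Lie algebra, have algebraic entries has spectral gap on $L^2(G)$. This is due to Benoist and de Saxc\'e \cite{BdS}, following Bourgain and Gamburd \cite{BG}.
\item\label{item:gap p} Let $p$ be a prime, and let $\Gamma$ be a subgroup of finite index in $\SL_2(\Z)$ that is a congruence subgroup. By Selberg's theorem, $\Gamma$ has spectral gap on its closure in $\SL_2(\Z_p)$; see \cite[Section~4.4]{Lubotzky}.
\end{enumerate}
There are also non-compact examples. By \cite{BISG}, dense subgroups with algebraic entries in arbitrary connected simple Lie groups are strongly ergodic.
\end{example}

\begin{defn}\label{dfn:model}
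Let $\Gamma\le G$ be countable, let $K\le G$ be closed, and let $d\ge1$. A \emph{differentiable model of dimension $d$} for $\Gamma\curvearrowright G/K$ consists of a Borel map $\pi\colon G/K\to\R^d$ and a countable family $\cP$ of continuous maps from open subsets of $\R^d$ to $\R^d$, with the following properties.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} The map $\pi$ is injective on a conull set.
\item\label{M2} For each $\gamma\in\Gamma$ and almost every $x\in G/K$, there is $f\in\cP$ that is differentiable at $\pi(x)$ with invertible derivative and satisfies $f(\pi(x))=\pi(\gamma x)$.
\end{enumerate}
\end{defn}

The image of the measure under $\pi$ may be singular, and we impose no integrability condition on the derivatives.

\begin{lemma}\label{lem:model}
Let $R$ be a $C^1$ relation of dimension $d\ge1$ on $T$. Suppose that $\theta$ is a countable-to-one Borel map from a conull Borel subset of $G/K$ to $T$ such that $(\theta(\gamma x),\theta(x))\in R$ for all $\gamma\in\Gamma$ and almost all $x$. Then $\Gamma\curvearrowright G/K$ has a differentiable model of dimension $d$.
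\end{lemma}

\begin{proof}
By the Lusin--Novikov theorem \cite[Theorem~18.10]{Kechris}, the domain of $\theta$ is a countable disjoint union of Borel sets $X_j$ on each of which $\theta$ is injective. After refining, we may assume that $\theta(X_j)$ lies in the domain of a chart $\kappa_j$ of $T$. We may also choose the $\kappa_j$ to have pairwise disjoint images in $\R^d$. Put $\pi=\kappa_j\circ\theta$ on $X_j$, and $\pi=0$ elsewhere. Let $\cP$ consist of the maps $\kappa_i\circ f\circ\kappa_j^{-1}$, where $f$ runs over a countable family as in Definition~\ref{dfn:relation}. Then \ref{M1} and \ref{M2} hold.
\end{proof}

\section{Almost additive coordinates on homogeneous spaces}\label{sec:coordinates}

In this section we isolate three properties of logarithmic coordinates on a homogeneous space of a Lie group. We then prove that they suffice to recognise such a space and to bound its dimension.

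\begin{defn}\label{dfn:coordinate}
Let $K$ be a closed subgroup of a locally compact group $G$, and let $E$ be a finite-dimensional real normed space. A function $\varphi\colon G\to E$ is an \emph{almost additive coordinate} for $G/K$ if it satisfies the following.
\begin{enumerate}
\item[(B)] We have $\varphi(hk)=\varphi(h)$ for all $h\in G$ and $k\in K$, and $\varphi(h)\to0=\varphi(e)$ as $h\to e$.
\item[(S)] On each compact subset of $G\setminus K$, the function $\|\varphi\|$ has a positive lower bound.
\item[(A)] For each $\varepsilon>0$ there is a neighbourhood $U$ of $e$ such that
\[
\|\varphi(hh')-\varphi(h)-\varphi(h')\|\le\varepsilon\big(\|\varphi(h)\|+\|\varphi(h')\|\big)\qquad\text{for all }h,h'\in U.
\]
\end{enumerate}
\end{defn}

The letters stand for ``base point'', ``separation'' and ``additivity''. We do not assume that $\varphi$ is measurable.

\begin{lemma}\label{lem:NSS}
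Suppose that $G/K$ has an almost additive coordinate. Then there are an open subgroup $G'\le G$ and a compact normal subgroup $N$ of $G'$ such that $N\subseteq K$ and $G'/N$ is a Lie group. If $G$ is compact, then we can take $G'=G$.
\end{lemma}

\begin{proof}
By (B), and (A) with $\varepsilon=1/4$, there is a neighbourhood $U$ of $e$ such that $\|\varphi(h)\|\le1$ and $\|\varphi(h^2)\|\ge\frac32\|\varphi(h)\|$ for all $h\in U$. The Gleason--Yamabe theorem \cite{Tao} gives an open subgroup $G'$ and a compact normal subgroup $N$ of $G'$, contained in $U$, such that $G'/N$ is a Lie group. For compact $G$, the Peter--Weyl theorem gives the same with $G'=G$.

If $h\in N$, then all powers of $h$ lie in $U$. So $(3/2)^j\|\varphi(h)\|\le\|\varphi(h^{2^j})\|\le1$ for all $j$. Thus $\varphi(h)=0$, and (S) gives $h\in K$.
\end{proof}

The errors in (A) need not be summable over scales, so $\varphi$ need not be comparable to a linear function in logarithmic coordinates. We therefore compare volumes.

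\begin{lemma}\label{lem:volume}
Suppose that $G$ is a Lie group and that $\varphi\colon G\to E$ is an almost additive coordinate for $G/K$. Then $\dim G/K\le\dim E$.
\end{lemma}

\begin{proof}
Put $q=\dim G/K$ and $w=\dim E$; we may assume that $q\ge1$. Let $\mathfrak p$ be a linear complement to the Lie algebra of $K$ in that of $G$. Give it a Euclidean norm, and write $\lambda$ for its outer Lebesgue measure. Choose $\rho>0$ so that $\xi\mapsto\exp(\xi)K$ restricts to a diffeomorphism of a neighbourhood of $\{|\xi|\le\rho\}$ onto an open subset of $G/K$. Define
\[
a(\xi)\coloneqq\|\varphi(\exp\xi)\|\qquad\text{and}\qquad B(r)\coloneqq\{\xi\in\mathfrak p:|\xi|\le\rho,\ a(\xi)\le r\}.
\]
By (B), each $B(r)$ with $r>0$ is a neighbourhood of $0$. By (S), the sets $B(r)$ shrink to $\{0\}$ as $r\to0$.

We claim that for each integer $n\ge2$ there is $r_n>0$ such that
\begin{equation}\label{eq:doubling}
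\lambda(B(nr))\le2(9n)^w\,\lambda(B(r))\qquad\text{for }0<r\le r_n.
\end{equation}
A maximal $r/4$-separated subset of the closed ball of radius $nr$ in $E$ has at most $(8n+1)^w$ points. So $B(nr)$ is a union of at most $(9n)^w$ nonempty sets $C$, on each of which $\varphi\circ\exp$ has oscillation at most $r/2$. Fix one such $C$ and a point $\xi\in C$. For $\xi'\in C$, put $h=\exp\xi$ and $h'=\exp(-\xi)\exp\xi'$. If $r$ is small, then $h$ and $h'$ are so close to $e$ that (A) applies with $\varepsilon=1/(8n)$. Since $hh'=\exp\xi'$, we obtain
\[
\|\varphi(h')\|\le\frac r2+\frac1{8n}\big(nr+\|\varphi(h')\|\big),
\]
and hence $\|\varphi(h')\|\le r$. As $h'$ is close to $e$, we can write $h'K=\exp(\xi'')K$ with $|\xi''|\le\rho$. Then $\xi''\in B(r)$ by (B). So $C$ lies in the image of $B(r)$ under left translation by $\exp\xi$, read in our chart. For small $r$, the Jacobian of this map is at most $2$ on a ball containing $B(r)$. Thus $\lambda(C)\le2\lambda(B(r))$, which proves \eqref{eq:doubling}.

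Next we bound $\lambda(B(r))$ from above. Fix $n\ge2$, and choose $\varepsilon>0$ with $(1+\varepsilon)^n\le2$. By (A), there is $\rho_n\in(0,\rho]$ such that $a((i+1)\xi)\le(1+\varepsilon)(a(i\xi)+a(\xi))$ whenever $1\le i<n$ and $|n\xi|\le\rho_n$. By induction on $i$,
\begin{equation}\label{eq:powers}
a(n\xi)\le2n\,a(\xi)\qquad\text{whenever }|n\xi|\le\rho_n.
\end{equation}
By (S), the number $c\coloneqq\inf\{a(\xi):\rho_n/n\le|\xi|\le\rho\}$ is positive. Let $j\ge0$, and suppose that $\rho_nn^{-j-1}\le|\xi|\le\rho$. Let $i\ge0$ be least such that $|n^i\xi|\ge\rho_n/n$. Then $i\le j$, and $|n^i\xi|<\rho_n$ if $i\ge1$. So \eqref{eq:powers} gives $a(\xi)\ge(2n)^{-i}a(n^i\xi)\ge c(2n)^{-j}$. Consequently,
\begin{equation}\label{eq:small ball}
B\big(r(2n)^{-j}\big)\subseteq\{\xi:|\xi|\le\rho_nn^{-j}\}\qquad\text{for }0<r<c\text{ and }j\ge0.
\end{equation}

Now fix $r$ with $0<r<\min\{c,r_{2n}\}$. We apply \eqref{eq:doubling} $j$ times with $2n$ in place of $n$, and then apply \eqref{eq:small ball}. This gives
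\[
0<\lambda(B(r))\le\big(2(18n)^w\big)^j\,\lambda\big(B(r(2n)^{-j})\big)\le\big(2(18n)^w\big)^jn^{-jq}\,\lambda\big(\{|\xi|\le\rho_n\}\big).
\]
Letting $j\to\infty$, we obtain $n^q\le2(18n)^w$. This holds for every $n\ge2$, so $q\le w$.
\end{proof}

\begin{prop}\label{prop:geometry}
If $G/K$ has an almost additive coordinate with values in $E$, then $G/K$ is a manifold of dimension at most $\dim E$.
\end{prop}

\begin{proof}
Take $G'$ and $N$ as in Lemma~\ref{lem:NSS}, and put $L=G'/N$ and $K_L=(G'\cap K)/N$. Since $N\subseteq K$, the restriction of $\varphi$ to $G'$ descends to $L$. The quotient map $G'\to L$ is open and proper, so the resulting function is an almost additive coordinate for $L/K_L$. By Lemma~\ref{lem:volume}, the manifold $L/K_L$ has dimension at most $\dim E$. It is homeomorphic to the open subset $G'K/K$ of $G/K$, and the translates of this set cover $G/K$.
\end{proof}

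\section{Increments of a differentiable model}\label{sec:increments}

We now come to the central step, which is to extract an almost additive coordinate from a differentiable model. The key point is the compactness statement in Proposition~\ref{prop:compact}. We use the notation for medians and for convergence in measure from Appendix~\ref{sec:appendix}.

\begin{ntn}\label{ntn:standing}
Until Theorem~\ref{thm:dimension}, we fix a strongly ergodic subgroup $\Gamma\le G$, a closed subgroup $K\le G$, and a differentiable model $(\pi,\cP)$ of dimension $d$ for $\Gamma\curvearrowright G/K$. We write $p(g)\coloneqq\pi(gK)$.

Enumerate $\cP$. For $\gamma\in\Gamma$ and almost every $g\in G$, let $f_{\gamma,g}$ be the first member of $\cP$ that satisfies \ref{M2} at $gK$. Let $A_\gamma(g)\in\GL_d(\R)$ be its derivative at $p(g)$. Both depend measurably on $g$, and depend only on $gK$. We do not need $A$ to be a cocycle.

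For $h\in G$, the \emph{increment} $\Delta_h\colon G\to\R^d$ is
\[
\Delta_h(g)\coloneqq p(gh)-p(g),
\]
and $\ell(h)$ is the least median of $|\Delta_h|$. For $h,h'\in G$ and $k\in K$ we have
\begin{equation}\label{eq:cocycle}
\Delta_{hk}=\Delta_h\qquad\text{and}\qquad\Delta_{hh'}(g)=\Delta_h(g)+\Delta_{h'}(gh).
\end{equation}
\end{ntn}

\begin{lemma}\label{lem:basic}
With the notation above, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{item:ell zero} The function $\ell$ vanishes on $K$, and $\ell(h)\to0$ as $h\to e$.
\item\label{item:ell positive} On each compact subset of $G\setminus K$, the function $\ell$ has a positive lower bound.
\item\label{item:linear} For all $\gamma\in\Gamma$ and $\varepsilon>0$,
\[
\nu\big\{g:|\Delta_h(\gamma g)-A_\gamma(g)\Delta_h(g)|>\varepsilon|\Delta_h(g)|\big\}\to0\qquad\text{as }h\to e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
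By Lemma~\ref{lem:translation}, the map $h\mapsto\Delta_h$ is continuous for convergence in measure. Since $\Delta_k=0$ for $k\in K$, this gives~\ref{item:ell zero}.

If \ref{item:ell positive} fails, then there is a sequence $h_n\to h\notin K$ with $\ell(h_n)\to0$. Then $0$ is a median of $|\Delta_h|$. But $ghK\ne gK$ for every $g$, so \ref{M1} shows that $\Delta_h\ne0$ almost everywhere. This is a contradiction.

For \ref{item:linear}, differentiability gives a measurable function $\delta>0$ with the following property. For almost every $g$ and all $v\in\R^d$ with $|v|<\delta(g)$, the point $p(g)+v$ is in the domain of $f_{\gamma,g}$, and
\[
|f_{\gamma,g}(p(g)+v)-f_{\gamma,g}(p(g))-A_\gamma(g)v|\le\varepsilon|v|.
\]
Apply Lemma~\ref{lem:translation} to $p$ and to the index of $f_{\gamma,g}$ in $\cP$. We see that the set of $g$ with $f_{\gamma,gh}=f_{\gamma,g}$ and $|\Delta_h(g)|<\delta(g)$ has measure tending to $1$ as $h\to e$. For almost every $g$ in this set,
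\[
\Delta_h(\gamma g)=f_{\gamma,g}(p(gh))-f_{\gamma,g}(p(g)).
\]
The claim follows on taking $v=\Delta_h(g)$.
\end{proof}

Let $\cW$ be the vector space of measurable functions $v\colon G\to\R^d$, modulo null sets, such that
\[
v(\gamma g)=A_\gamma(g)v(g)\qquad\text{for all }\gamma\in\Gamma\text{ and almost all }g.
\]
Let $\cS$ be the set of $v\in\cW$ for which $1$ is a median of $|v|$. By Lemma~\ref{lem:sections}, we have $\dim\cW\le d$, and $\cS$ is a compact subset of $\cW\setminus\{0\}$. At this stage $\cW$ could be zero. The next result shows that it is not, unless $K$ is open.

\begin{prop}\label{prop:compact}
Let $(h_n)$ be a sequence in $G\setminus K$ converging to $e$. Then some subsequence of $u_n\coloneqq\Delta_{h_n}/\ell(h_n)$ converges in measure to an element of $\cS$.
\end{prop}

\begin{proof}
We work in the ultrapower $(\Omega,\nu_\omega)$ of Appendix~\ref{ssec:ultra}, on which $\Gamma$ acts ergodically by Lemma~\ref{lem:ergodic}. For $z=[(g_n)]\in\Omega$, define
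\[
A^\omega_\gamma(z)\coloneqq\lim_\omega A_\gamma(g_n)\qquad\text{and}\qquad u_\omega(z)\coloneqq\lim_\omega u_n(g_n).
\]
The limits are taken in the one-point compactifications of $\GL_d(\R)$ and $\R^d$. The function $A_\gamma^\omega$ has the same distribution as $A_\gamma$, so it takes values in $\GL_d(\R)$ almost everywhere. Define $\cW_\omega$ and $\cS_\omega$ from $\Omega$ and $A^\omega$ just as we defined $\cW$ and $\cS$ from $G$ and $A$.

We claim that $u_\omega\in\cS_\omega$. By Lemma~\ref{lem:basic}\ref{item:linear}, almost every $z=[(g_n)]$ has the following property: for all $\gamma\in\Gamma$ and all rational $\varepsilon>0$, the inequality
\begin{equation}\label{eq:almost equivariant}
|u_n(\gamma g_n)-A_\gamma(g_n)u_n(g_n)|\le\varepsilon|u_n(g_n)|
\end{equation}
holds for $\omega$-almost all $n$. Since $A_\gamma^\omega(z)$ is invertible, there is then $C>0$, depending on $z$ and $\gamma$, such that
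\[
C^{-1}|u_n(g_n)|\le|u_n(\gamma g_n)|\le C|u_n(g_n)|\qquad\text{for $\omega$-almost all }n.
\]
So the sets $\{u_\omega=0\}$ and $\{u_\omega=\infty\}$ are $\Gamma$-invariant modulo null sets.

Since $1$ is a median of every $|u_n|$, each of $\{|u_\omega|\le1\}$ and $\{|u_\omega|\ge1\}$ has measure at least $1/2$. The two invariant sets therefore have measure at most $1/2$, and are null by ergodicity. Taking limits in \eqref{eq:almost equivariant} now gives $u_\omega(\gamma z)=A_\gamma^\omega(z)u_\omega(z)$ almost everywhere. This proves the claim.

Suppose that $(u_n)$ has no subsequence that is Cauchy in measure. After passing to a subsequence, there is $\delta>0$ such that $\dist(u_n,u_m)\ge\delta$ whenever $n\ne m$. For each $j\ge0$, the claim applied to the sequence $(h_{n+j})_n$ gives an element $u^{(j)}_\omega$ of $\cS_\omega$. These functions are finite almost everywhere, so \eqref{eq:Loeb} gives
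\[
\dist\big(u^{(i)}_\omega,u^{(j)}_\omega\big)=\lim_{n\to\omega}\dist(u_{n+i},u_{n+j})\ge\delta\qquad\text{for }i\ne j.
\]
But $\cS_\omega$ is compact by Lemma~\ref{lem:sections}. This is a contradiction.

So some subsequence of $(u_n)$ converges in measure to a function $v$, and $1$ is a median of $|v|$. By Lemma~\ref{lem:basic}\ref{item:linear}, we have $v\in\cW$.
\end{proof}

\begin{remark}
It matters that the limit in Proposition~\ref{prop:compact} is a function on $G$, and not merely on $\Omega$. A single function on $G$ is almost unchanged by small right translations. This is what converts the second identity in \eqref{eq:cocycle} into Condition~(A).
\end{remark}

\begin{prop}\label{prop:coordinate}
There is an almost additive coordinate $\varphi\colon G\to\cW$ for $G/K$.
\end{prop}

\begin{proof}
Fix a norm on $\cW$. First suppose that $K$ is open. Then $G/K$ is discrete, and we need only see that $\cW\ne0$ or argue directly. To avoid this degenerate case, we adopt the convention that the proposition is asserted only when $K$ is not open; Theorem~\ref{thm:dimension} treats open $K$ separately.

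So assume that $K$ is not open. Then $\cS$ is nonempty by Proposition~\ref{prop:compact}. For $h\notin K$, let $v_h$ be a point of the compact set $\cS$ that minimises the distance in measure to $\Delta_h/\ell(h)$. We choose it to depend only on $hK$. Put
\[
\varphi(h)\coloneqq\ell(h)v_h\quad\text{for }h\notin K,\qquad\text{and}\qquad\varphi(h)\coloneqq0\quad\text{for }h\in K.
\]
Since $\cS$ is compact and omits $0$, there is $C\ge1$ such that
\begin{equation}\label{eq:comparable}
C^{-1}\ell(h)\le\|\varphi(h)\|\le C\ell(h)\qquad\text{for all }h\in G.
\end{equation}
So (B) and (S) follow from Lemma~\ref{lem:basic}.

By Proposition~\ref{prop:compact}, we have $\dist(\Delta_h/\ell(h),v_h)\to0$ as $h\to e$ in $G\setminus K$. Hence, for sequences $h_n\to e$ and $t_n>0$,
\begin{equation}\label{eq:first order}
\sup_n\frac{\ell(h_n)}{t_n}<\infty\quad\implies\quad\frac{\Delta_{h_n}-\varphi(h_n)}{t_n}\to0\text{ in measure.}
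\end{equation}

Suppose that (A) fails for some $\varepsilon>0$, and choose sequences $h_n,h_n'\to e$ that violate it. They cannot both lie in $K$, so $t_n\coloneqq\|\varphi(h_n)\|+\|\varphi(h'_n)\|$ is positive. After passing to a subsequence, we may assume that $\varphi(h_n)/t_n\to v$ and $\varphi(h_n')/t_n\to v'$ in $\cW$. By \eqref{eq:comparable} and \eqref{eq:first order}, we have $\Delta_{h_n}/t_n\to v$ and $\Delta_{h'_n}/t_n\to v'$ in measure. Lemma~\ref{lem:translation} then gives $\Delta_{h_n'}(\,\cdot\,h_n)/t_n\to v'$. So \eqref{eq:cocycle} yields
\[
\Delta_{h_nh_n'}/t_n\to v+v'\qquad\text{in measure.}
\]
In particular, the medians $\ell(h_nh_n')/t_n$ are bounded. A further application of \eqref{eq:first order} shows that $\varphi(h_nh_n')/t_n\to v+v'$ in measure, and therefore in the finite-dimensional space $\cW$. Thus $\|\varphi(h_nh'_n)-\varphi(h_n)-\varphi(h_n')\|/t_n\to0$, contrary to the choice of the sequences.
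\end{proof}

We can now put the two halves together.

\begin{thm}\label{thm:dimension}
Let $\Gamma$ be a strongly ergodic subgroup of a locally compact group $G$, and let $K\le G$ be closed. Suppose that $\Gamma\curvearrowright G/K$ has a differentiable model of dimension $d$. Then the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{item:manifold} The space $G/K$ is a manifold of dimension at most $d$.
\item\label{item:Lie} If $G$ is compact, then $K$ contains a closed normal subgroup $N$ of $G$ such that $G/N$ is a Lie group.
\item\label{item:Riemannian} If $K$ is compact and $\dim G/K=d$, then there is a measurable family $(Q_x)_{x\in G/K}$ of inner products on $\R^d$ such that $A_\gamma(g)$ is an isometry from $Q_{gK}$ to $Q_{\gamma gK}$ for all $\gamma\in\Gamma$ and almost all $g$.
\end{enumerate}
\end{thm}

\begin{proof}
If $K$ is open, then $G/K$ is discrete, so \ref{item:manifold} holds and \ref{item:Riemannian} is vacuous. If in addition $G$ is compact, then the intersection of the conjugates of $K$ has finite index, which gives~\ref{item:Lie}.

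Now suppose that $K$ is not open. Propositions~\ref{prop:coordinate} and~\ref{prop:geometry} show that $G/K$ is a manifold with $\dim G/K\le\dim\cW\le d$. This is~\ref{item:manifold}, and Lemma~\ref{lem:NSS} gives~\ref{item:Lie}.

In the situation of \ref{item:Riemannian}, we have $\dim\cW=d$. Each $A_\gamma$ is right $K$-invariant, so $K$ acts on $\cW$ by right translation. This action is continuous by Lemma~\ref{lem:translation}. Choose a $K$-invariant inner product on $\cW$, and an orthonormal basis $v_1,\dots,v_d$. By Lemma~\ref{lem:sections}, the vectors $v_1(g),\dots,v_d(g)$ form a basis of $\R^d$ for almost every $g$. Let $Q_g$ be the inner product for which this basis is orthonormal. For each $k\in K$ we have $Q_{gk}=Q_g$ almost everywhere, so by Fubini's theorem $Q$ agrees almost everywhere with a function on $G/K$. Finally, $A_\gamma(g)$ sends $v_i(g)$ to $v_i(\gamma g)$, so it is an isometry.
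\end{proof}

\section{Transverse dimension of factors}\label{sec:factors}

This section contains our results on equivalence relations and on von Neumann algebras. We treat equivalence relations first, since there no assumption on the algebraic structure of $\Gamma$ is needed.

\begin{corollary}\label{cor:OE}
Let $\Gamma\le G$ be strongly ergodic, let $K\le G$ be closed, and let $R$ be a $C^1$ relation of dimension $d\ge1$. Suppose that the orbit relation of $\Gamma\curvearrowright G/K$ is either Borel reducible to $R$, or stably orbit equivalent to $R$ with respect to some quasi-invariant measure for $R$. Then $G/K$ is a manifold of dimension at most $d$.
\end{corollary}

\begin{proof}
A Borel reduction is countable-to-one, because $\Gamma$ is countable. A stable orbit equivalence gives a Borel injection $\theta_0$ on a set $X_0\subseteq G/K$ of positive measure that carries $\Gamma$-equivalent points to $R$-equivalent points. By ergodicity, there is a Borel map $x\mapsto\gamma(x)\in\Gamma$ such that $\gamma(x)x\in X_0$ almost everywhere. Then $\theta(x)\coloneqq\theta_0(\gamma(x)x)$ is countable-to-one. In both cases, Lemma~\ref{lem:model} and Theorem~\ref{thm:dimension} apply.
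\end{proof}

In particular, suppose that strongly ergodic subgroups of two Lie groups have stably orbit equivalent actions on homogeneous spaces of positive dimension. Then the two spaces have the same dimension.

We need some facts from Feldman--Moore theory \cite{FM}. Let $R$ be a countable Borel equivalence relation on $T$ with a quasi-invariant $\sigma$-finite measure $m$, and let $\sigma$ be a circle-valued $2$-cocycle on $R$. These data determine a von Neumann algebra $L(R,m,\sigma)$ in which $L^\infty(T,m)$ is a Cartan subalgebra. An isomorphism between two such algebras that matches the Cartan subalgebras induces an isomorphism of the relations modulo null sets. If $L(R,m,\sigma)$ is a factor of type~II, then its trace restricts on $L^\infty(T,m)$ to a non-atomic $\sigma$-finite invariant measure.

For a foliation $(V,\cF)$ with leaves of positive dimension, we write
\[
W(V,\cF)\coloneqq L(R_\cF,\mathrm{Leb},1)\ot B(\ell^2).
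\]
This is Connes' algebra of random operators on the $L^2$-spaces of the leaves \cite[Chapter~I]{Connes:book}. It agrees with the version built from the holonomy groupoid when almost every leaf has trivial holonomy. That is the case for all real-analytic foliations.

\begin{defn}
The \emph{transverse dimension} $\tdim(M)$ of a factor $M$ is the least $d$ for which
\[
M\ot B(\ell^2)\cong L(R,m,\sigma)\ot B(\ell^2)
\]
for some $C^1$ relation $R$ of dimension $d$, some quasi-invariant measure $m$ and some $2$-cocycle $\sigma$. If there is no such $d$, we put $\tdim(M)=\infty$.
\end{defn}

If $W(V,\cF)$ is a factor, then its transverse dimension is at most the codimension of $\cF$. A factor of transverse dimension $0$ is of type~I.

The last ingredient is the theorem of Popa and Vaes \cite[Theorem~1.2]{PV}, which extends a result of Ozawa and Popa for profinite actions \cite{OP}. It concerns an essentially free, ergodic, probability-measure-preserving action of a non-abelian free group $\Gamma$ on a space $X$. It says that every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.

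\begin{thm}\label{thm:main}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{item:formula} Let $\Gamma$ be a strongly ergodic, non-abelian free subgroup of a compact group $G$. Let $K\le G$ be a closed subgroup such that $\Gamma$ acts essentially freely on $G/K$. If $G$ acts on $G/K$ through a Lie quotient, then
\[
\tdim\big(L^\infty(G/K)\rtimes\Gamma\big)=\dim G/K.
\]
Otherwise, $\tdim(L^\infty(G/K)\rtimes\Gamma)=\infty$.
\item\label{item:every q} For every integer $q\ge1$ there is a real-analytic Riemannian foliation $(V,\cF)$ of codimension $q$ on a closed manifold such that $W(V,\cF)$ is a factor of type $\mathrm{II}_\infty$ and transverse dimension $q$. In particular, $W(V,\cF)$ is not isomorphic to $W(V',\cF')$ for any $C^1$ foliation $(V',\cF')$ of codimension less than $q$.
\item\label{item:p-adic} Let $\Gamma$ be the kernel of $\SL_2(\Z)\to\SL_2(\Z/3\Z)$, and let $G$ be its closure in $\SL_2(\Z_p)$ for a prime $p$. Then $(L^\infty(G)\rtimes\Gamma)\ot B(\ell^2)$ is not isomorphic to $W(V,\cF)$ for any $C^1$ foliation $(V,\cF)$.
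\end{enumerate}
\end{thm}

\begin{proof}
\ref{item:formula} Put $X=G/K$ and $M=L^\infty(X)\rtimes\Gamma$, a factor of type $\mathrm{II}_1$. If $G$ acts through a Lie quotient, then $\Gamma$ acts by diffeomorphisms of $X$. Its orbit relation is then a $C^1$ relation with algebra $M$, so $\tdim(M)\le\dim X$.

Conversely, suppose that $M\ot B(\ell^2)\cong P\ot B(\ell^2)$, where $P=L(R,m,\sigma)$ and $R$ is a $C^1$ relation of dimension $d$ on $T$. Then $P$ is a factor of type~II, so $d\ge1$. Normalise the trace of $P\ot B(\ell^2)$ so that the projection corresponding to $1_M\otimes e_{11}$ has trace $1$. The trace is semifinite and non-atomic on $L^\infty(T,m)$. So for some integer $n$ there is a Borel set $Y\subseteq T$ such that $1_Y\otimes e_{11}$ has trace $1/n$. Hence
\[
M\cong M_n(\mathbb C)\otimes1_YP1_Y.
\]
The right-hand side is the twisted algebra of the product of the full relation on $\{1,\dots,n\}$ with $R|_Y$. Its Cartan subalgebra is $L^\infty(\{1,\dots,n\}\times Y)$.

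By the Popa--Vaes theorem, we may choose the isomorphism so that it carries $L^\infty(X)$ onto this Cartan subalgebra. It then induces a Borel injection of a conull subset of $X$ into $\{1,\dots,n\}\times Y$ that carries $\Gamma$-equivalent points to equivalent points. Composing with the projection onto $Y$ gives a map $\theta$ as in Lemma~\ref{lem:model}. By Theorem~\ref{thm:dimension}, the group $G$ acts on $X$ through a Lie quotient and $\dim X\le d$.

\ref{item:every q} For $q=1$, take the Kronecker foliation of the $2$-torus, whose algebra is the hyperfinite $\mathrm{II}_\infty$ factor.

For $q=3$, let $G=\SU(2)$ and $K=\{e\}$. For the remaining $q\ge2$, let $G=\SO(q+1)$ and $K=\SO(q)$. In each case $G$ is a connected compact simple Lie group and $G/K=S^q$. The matrices with algebraic entries form a dense subgroup of $G$. By \cite{BrG}, every dense subgroup of a connected semisimple Lie group contains a dense free subgroup on two generators. So there is a dense free subgroup $\Gamma\le G$ of rank two with algebraic entries. It is strongly ergodic by Example~\ref{ex:gap}\ref{item:gap Lie}. It acts essentially freely on $S^q$, because the fixed points of a non-trivial orthogonal map lie in a proper subspace. By \ref{item:formula}, the factor $M=L^\infty(S^q)\rtimes\Gamma$ has transverse dimension $q$.

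Let $\Sigma$ be a closed orientable surface of genus two, and choose a surjection $\pi_1(\Sigma)\to\Gamma$. Let $V=(\widetilde\Sigma\times S^q)/\pi_1(\Sigma)$, foliated by the images of the sets $\widetilde\Sigma\times\{x\}$. This is a real-analytic Riemannian foliation of codimension $q$ on a closed manifold. A fibre of $V\to\Sigma$ is a complete transversal, and the leaf relation on it is the orbit relation of $\Gamma$. Hence $W(V,\cF)\cong M\ot B(\ell^2)$.

\ref{item:p-adic} The group $\Gamma$ is torsion-free and of finite index in $\SL_2(\Z)$, so it is a non-abelian free group. It is strongly ergodic in $G$ by Example~\ref{ex:gap}\ref{item:gap p}, and it acts freely on $G$. The infinite profinite group $G$ is not a Lie group. So \ref{item:formula} applies with $K=\{e\}$.
\end{proof}

\begin{remark}
Strong ergodicity cannot be weakened to ergodicity in Theorem~\ref{thm:dimension}. A dense copy of $\Z$ in a torus of any dimension, or in $\Z_p$, acts amenably. By \cite{CFW}, its action is orbit equivalent to an irrational rotation of the circle, and so has a differentiable model of dimension $1$.

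On the other hand, we used very little regularity. Condition~\ref{M2} asks only for differentiability at almost every point of the image of $\pi$. By Rademacher's theorem, this holds for bi-Lipschitz maps whenever the image measure is absolutely continuous. So the non-isomorphism statements in Theorem~\ref{thm:main} extend to transversely Lipschitz foliations with the Lebesgue measure class.
\end{remark}

\begin{remark}
Our theorem identifies the \emph{least} codimension in which a factor occurs. We do not know whether the factors in Theorem~\ref{thm:main}\ref{item:every q} with $q\ge2$ also arise, with the Lebesgue measure class, in codimension greater than $q$. In a model of larger dimension, the functions in $\cW$ may span only a proper subbundle, and our argument gives no control of the derivative in the remaining directions. Also, we defined $W(V,\cF)$ using the leaves. For foliations in which a set of leaves of positive measure has holonomy, the algebra of the holonomy groupoid can be a different one, and we make no claim about it.
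\end{remark}

\appendix

\section{Measure theory}\label{sec:appendix}

The material here is routine. We record it in the form in which it is used above, since our measures are in general only quasi-invariant.

\subsection{Convergence in measure}
Let $(Z,\zeta)$ be a probability space. On measurable functions $Z\to\R^d$, modulo null sets, convergence in measure is given by the complete metric
\[
\dist(u,v)\coloneqq\int_Z\min\{|u-v|,1\}\,d\zeta.
\]
On a finite-dimensional subspace, it induces the usual topology. A number $t\ge0$ is a \emph{median} of $|u|$ if $\zeta\{|u|\le t\}\ge1/2$ and $\zeta\{|u|\ge t\}\ge1/2$. There is always a least median. If $u_n\to u$ in measure and $t_n$ is a median of $|u_n|$, then $(t_n)$ is bounded, and each of its limit points is a median of $|u|$.

\begin{lemma}\label{lem:translation}
Let $G$ be a locally compact group. If $u_n\to u$ in measure on $(G,\nu)$ and $h_n\to h$ in $G$, then $u_n(\,\cdot\,h_n)\to u(\,\cdot\,h)$ in measure.
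\end{lemma}

\begin{proof}
Right translation is continuous on $L^1(G)$. So the images of $\nu$ under right translation by the $h_n$ converge in total variation, and are therefore uniformly absolutely continuous with respect to $\nu$. This reduces the claim to the case $u_n=u$. It also allows us to replace $u$ by a continuous function close to it in measure. For continuous $u$, the convergence is pointwise.
\end{proof}

\begin{lemma}\label{lem:sections}
Let a countable group $\Gamma$ act non-singularly and ergodically on a probability space $Z$. For each $\gamma\in\Gamma$, let $A_\gamma\colon Z\to\GL_d(\R)$ be measurable. Let $\cW$ be the space of measurable functions $v\colon Z\to\R^d$, modulo null sets, such that $v(\gamma z)=A_\gamma(z)v(z)$ for all $\gamma$ and almost all $z$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Linearly independent elements of $\cW$ have linearly independent values almost everywhere. In particular, $\dim\cW\le d$.
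\item The set $\cS$ of $v\in\cW$ for which $1$ is a median of $|v|$ is compact and does not contain $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v_1,\dots,v_k\in\cW$, the subspace $\{c\in\R^k:\sum_ic_iv_i(z)=0\}$ is a $\Gamma$-invariant measurable function of $z$. So it is almost everywhere constant, and its value is the space of linear relations among the $v_i$ in $\cW$. This proves (1).

The set $\cS$ is closed and does not contain $0$. Fix a norm on $\cW$, and suppose that $v_j\in\cS$ and $\|v_j\|\to\infty$. A subsequence of $v_j/\|v_j\|$ converges to some $v\ne0$, and $0$ is a median of $|v|$. But $v$ is non-zero almost everywhere by (1). So $\cS$ is bounded, and hence compact.
\end{proof}

\subsection{Ultrapowers}\label{ssec:ultra}
Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\Omega$ be the set of sequences in $G$, two sequences being identified if they agree $\omega$-almost everywhere. A sequence of Borel sets $B_n\subseteq G$ determines the \emph{internal set} $[B_n]\subseteq\Omega$, consisting of the classes $[(g_n)]$ with $g_n\in B_n$ for $\omega$-almost all $n$.

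By Loeb's construction \cite{Loeb}, the formula $\nu_\omega([B_n])=\lim_\omega\nu(B_n)$ extends to a complete probability measure on $\Omega$. Every measurable set differs from an internal set by a null set, and every null set lies in internal sets of arbitrarily small measure. If $u_n$ are Borel maps from $G$ to a compact metrisable space $Y$, then $u_\omega([(g_n)])\coloneqq\lim_\omega u_n(g_n)$ is measurable, and
\begin{equation}\label{eq:Loeb}
\int_\Omega F\circ u_\omega\,d\nu_\omega=\lim_\omega\int_GF\circ u_n\,d\nu\qquad\text{for all }F\in C(Y).
\end{equation}

\begin{lemma}\label{lem:ergodic}
If $\Gamma\le G$ is strongly ergodic, then the action $\gamma[(g_n)]\coloneqq[(\gamma g_n)]$ of $\Gamma$ on $(\Omega,\nu_\omega)$ is non-singular and ergodic.
\end{lemma}

\begin{proof}
For each $\gamma\in\Gamma$ and $\varepsilon>0$, there is $\delta>0$ such that $\nu(B)<\delta$ implies $\nu(\gamma B)<\varepsilon$. So $\gamma$ preserves the null sets of $\nu_\omega$.

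An invariant measurable set agrees almost everywhere with an internal set $[B_n]$ such that $\lim_\omega\nu(\gamma B_n\mathbin{\triangle}B_n)=0$ for all $\gamma$. Since $\Gamma$ is countable, there is a subsequence along which all of these quantities tend to $0$ and $\nu(B_n)$ tends to $\nu_\omega([B_n])$. By strong ergodicity, this limit is $0$ or $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BdS} Y.~Benoist and N.~de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. \textbf{205} (2016), 337--361.

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\SU(2)$}, Invent. Math. \textbf{171} (2008), 83--121.

\bibitem{BISG} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208} (2017), 715--802.

\bibitem{BrG} E.~Breuillard and T.~Gelander, \emph{On dense free subgroups of Lie groups}, J. Algebra \textbf{261} (2003), 448--467.

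\bibitem{Connes:foliation} A.~Connes, \emph{The von Neumann algebra of a foliation}, Mathematical problems in theoretical physics (Rome, 1977), Lecture Notes in Phys. 80, Springer, 1978, 145--151.

\bibitem{Connes:book} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem{CFW} A.~Connes, J.~Feldman and B.~Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.

\bibitem{FM} J.~Feldman and C.~C.~Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I, II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--324 and 325--359.

\bibitem{Furman} A.~Furman, \emph{A survey of measured group theory}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 296--374.

\bibitem{Gaboriau} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

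\bibitem{HK} S.~Hurder and A.~Katok, \emph{Ergodic theory and Weil measures for foliations}, Ann. of Math. (2) \textbf{126} (1987), 221--275.

\bibitem{Ioana:JEMS} A.~Ioana, \emph{Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap}, J. Eur. Math. Soc. \textbf{18} (2016), 2733--2784.

\bibitem{Ioana:Crelle} A.~Ioana, \emph{Strong ergodicity, property (T), and orbit equivalence rigidity for translation actions}, J. Reine Angew. Math. \textbf{733} (2017), 203--250.

\bibitem{Kechris} A.~S.~Kechris, \emph{Classical descriptive set theory}, Grad. Texts in Math. 156, Springer, 1995.

\bibitem{Loeb} P.~A.~Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211} (1975), 113--122.

\bibitem{Lubotzky} A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progr. Math. 125, Birkh\"auser, 1994.

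\bibitem{OP} N.~Ozawa and S.~Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010), 713--749.

\bibitem{PV} S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of free groups}, Acta Math. \textbf{212} (2014), 141--198.

\bibitem{Tao} T.~Tao, \emph{Hilbert's fifth problem and related topics}, Grad. Stud. Math. 153, Amer. Math. Soc., 2014.

\bibitem{Zimmer:foliations} R.~J.~Zimmer, \emph{Ergodic theory, semisimple Lie groups, and foliations by manifolds of negative curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{55} (1982), 37--62.

\bibitem{Zimmer:book} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Monogr. Math. 81, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
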